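# Undecidability of equilibrium payoffs in two-player repeated games

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work studies the equilibrium payoffs of discounted repeated games with two players, perfect monitoring and mixed strategies. For every rational discount factor we construct a single finite game in which it is undecidable whether a given rational vector is an equilibrium payoff. We also show that no algorithm approximates the best total payoff of an equilibrium. Both results hold for Nash and for subgame-perfect equilibria, with or without public randomization. The proof uses a quadratic constraint that resembles the probability-raising constraint from causality analysis in Markov decision processes. All equilibria are made to satisfy our constraint, and the payoffs that satisfy it with equality encode non-halting computations.

## 1 Introduction

Firms, network providers and software agents often face the same partners again and again. Their cooperation then rests on the effect that present actions have on future treatment. To analyze such a system, one needs to know which outcomes can be sustained when everyone follows their own interest.

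The basic model is the discounted repeated game, in which a finite game is played in every round and future payoffs are discounted by a factor $\delta<1$. The folk theorem describes the equilibrium payoffs as $\delta$ tends to $1$ [FM86]. For a given $\delta$, Abreu, Pearce and Stacchetti characterize them as the greatest fixed point of an operator on sets [APS90]. This characterization underlies the standard numerical methods, but it does not say when to stop iterating. Two questions remain.

- **(Q1)** Can one decide whether a given vector is an equilibrium payoff?
- **(Q2)** Can one compute the set of equilibrium payoffs up to a given error?

For two players with pure strategies and public randomization, the answers are positive. Abreu and Sannikov proved that the subgame-perfect payoffs form a polygon with at most three vertices per action profile [AS14]. For mixed strategies we are not aware of an earlier answer to either question, for any number of players above one. We show that both answers are negative already for two players.

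Our proof uses a constraint that resembles one of Baier, Piribauer and Ziemek [BPZ24, Section 4.2]. They ask whether a cause raises the probability of an effect under all schedulers of a Markov decision process. They reduce this statement about arbitrary history-dependent behavior to one quadratic inequality, which in terms of true and false positives and negatives reads
$$\mathsf{tp}\cdot\mathsf{tn}>\mathsf{fp}\cdot\mathsf{fn}.$$
They then use the curvature of this constraint to remove certain random choices from schedulers.

We use our constraint to build a hard instance. We design a game in which every equilibrium payoff, read as the recall and specificity of a classifier, satisfies $\mathsf{tp}\cdot\mathsf{tn}\le 2\cdot\mathsf{fp}\cdot\mathsf{fn}$. The boundary of this region is strictly curved, so a boundary point is not a lottery over other equilibrium payoffs. It can therefore serve as an exact memory, although the game itself has no states.

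### Contributions

We introduce rule systems, which are one-dimensional branching systems that simulate two-counter machines (Section 3). We then realize every rule system on the boundary of the equilibrium payoff set of a two-player game (Section 4). This yields the negative answers to (Q1) and (Q2) for every rational $\delta\in(0,1)$ (Section 5). Table 1 summarizes the results.

| two players | pure strategies, public signal | mixed strategies, with or without public signal |
|---|---|---|
| payoff set | polygon [AS14] | need not be semialgebraic (Corollary 5.4) |
| membership | decidable, as a consequence of [AS14] | undecidable for a fixed game (Theorem 5.1) |
| best total payoff | computable, as a consequence of [AS14] | not approximable (Corollary 5.3) |

*Table 1: Subgame-perfect payoffs of discounted repeated games. The right column also holds for Nash equilibria.*

### Related work

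Judd, Yeltekin and Conklin compute inner and outer approximations for pure strategies [JYC03]. Abreu, Brooks and Sannikov extend the approach of [AS14] to stochastic games and find infinitely many extreme payoffs with more than two players [ABS20]. Berg and Schoenmakers construct mixed-strategy equilibria from continuation payoffs that keep the players indifferent [BS17]. Finding *some* Nash equilibrium takes polynomial time for two players with average payoffs [LS05] and is PPAD-hard for three players with discounting [BCI+10]. Dargaj and Simonsen study computable strategies that have no computable best response [DS22]. Their results concern individual strategies, whereas ours concern the payoff set.

The closest undecidability results are for games on graphs. Ummels and Wojtczak treat Nash equilibria with payoff constraints in turn-based stochastic games with many players [UW11]. Bouyer, Markey and Stan treat concurrent games with three players and terminal rewards [BMS14]. Both use undiscounted objectives and keep the control state of a machine in the state of the game. For turn-based games, Brice records the discounted case as open [Bri26, Section 10.1.2]. Our games have two players, simultaneous moves, discounting and a single state.

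Several ingredients below are known. The one-round description of equilibria and the use of worst punishments are from [Abr88, APS90]. Bounding payoffs direction by direction follows Fudenberg and Levine [FL94]. Exact penalty functions go back to Zangwill [Zan67]. Side branches that verify counter tests are standard, see [UW11]. Chodil and Kučera use points in convex position to encode counters in probabilistic logic [CK24]. A similar quadratic constraint appears in [BPZ24], as described above.

## 2 Preliminaries

Vectors are compared componentwise, and $\operatorname{conv}$ denotes the convex hull. Throughout the paper, a rational discount factor $\delta\in(0,1)$ is fixed.

### 2.1 Discounted repeated games

A *stage game* $G$ consists of finite action sets $A_1,A_2$ and a payoff function $u=(u_1,u_2)\colon A_1\times A_2\to\mathbb Q^2$, extended bilinearly to mixed actions. In each round $k\ge0$ of the repeated game, the players independently draw actions $a_k$ and $b_k$. Both then observe these actions, but not the distributions they were drawn from. The payoff vector is the expectation of
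$$(1-\delta)\sum_{k\ge0}\delta^k u(a_k,b_k).$$
With *public randomization*, every round starts with a fresh uniform signal from $[0,1]$ that both players observe. A strategy measurably assigns a mixed action to each history.

A pair of strategies is a *Nash equilibrium* if neither player gains by changing her strategy. It is *subgame perfect* if this holds after every history. We write $\mathrm{NE}(G)$ and $\mathrm{SPE}(G)$ for the payoff sets, with the superscript $\mathrm{pub}$ under public randomization. The symbol $\mathcal E(G)$ stands for any one of these four sets. Since signals can be ignored,
$$\mathrm{SPE}(G)\subseteq\mathcal E(G)\subseteq\mathrm{NE}^{\mathrm{pub}}(G).\tag{1}$$
An increasing affine transformation of a player's payoffs does not change the equilibria.

### 2.2 One-round conditions for equilibria

We say that $G$ *allows quitting* if each player has an action $\mathsf{quit}$ that pays her $0$ against every action, and $(\mathsf{quit},\mathsf{quit})$ is a Nash equilibrium of $G$. We assume this for the rest of the subsection.

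**Definition 2.1 (Enforceable payoffs).** For $X\subseteq\mathbb R^2$, let $B(X)$ be the set of all $v$ for which there are mixed actions $x,y$ and points $w^{ab}\in X$ satisfying the following conditions and their analogues for player 2.

- **(E1)** $v_1=\sum_b y_b\big((1-\delta)u_1(a,b)+\delta w^{ab}_1\big)$ for all $a$ with $x_a>0$.
- **(E2)** $v_1\ge(1-\delta)u_1(a,y)$ for all $a\in A_1$.

A nonempty compact convex set $W$ is *stable* if $W\subseteq\operatorname{conv}B(W)$. ◁

Condition (E2) for $\mathsf{quit}$ gives $v\ge0$, so stable sets are nonnegative. Averaging (E1) gives
$$v=\sum_{a,b}x_ay_b\big((1-\delta)u(a,b)+\delta w^{ab}\big).\tag{2}$$
If $X$ is compact, then so is $B(X)$, because (E1) becomes a closed condition after multiplication by $x_a$. We will repeatedly use the following consequence of stability:
$$\text{for every linear form } f \text{ there is } v\in B(W) \text{ with } f(v)\ge\max\nolimits_W f.\tag{3}$$

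The next two lemmata are standard. We include proofs for the form we need.

**Lemma 2.2.** *If $X$ is bounded and $X\subseteq B(X)$, then $X\subseteq\mathrm{SPE}(G)$.*

*Proof.* The players keep track of a promised payoff $v\in X$ and play the corresponding $x,y$. If the outcome $(a,b)$ has $x_ay_b>0$, the new promise is $w^{ab}$. Otherwise both quit forever. By (2) and boundedness, the expected payoff equals the promise. An action in the support yields exactly the promise by (E1), and any other action yields at most the promise by (E2). Quitting forever is subgame perfect. The one-shot deviation principle [MS06] completes the proof. ∎

**Lemma 2.3.** *Every point of $\mathrm{NE}^{\mathrm{pub}}(G)$ lies in a stable set.*

*Proof.* Fix an equilibrium. Let $V_k$ and $V_k'$ be its normalized continuation payoffs in round $k$, before and after the signal. They are bounded random vectors, and $V_0$ is the equilibrium payoff. Let $W$ be the closed convex hull of the supports of the distributions of all $V_k$.

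Given the history and signal of round $k$, let $x,y$ be the prescribed mixed actions. Let $w^{ab}$ be the value of $V_{k+1}$ after the outcome $(a,b)$. Almost surely, $w^{ab}\in W$ whenever $x_ay_b>0$. The other $w^{ab}$ do not affect (E1), and we replace them by points of $W$.

We claim that $v=V_k'$ almost surely satisfies (E1) and (E2). The value $v_1$ is the $x$-average of the right-hand sides of (E1). If (E1) failed with positive probability, some action $a$ with $x_a>0$ would therefore yield more than $v_1$ on a set of positive probability. Player 1 would gain by playing $a$ there and then returning to her strategy. If (E2) failed with positive probability, she would gain by playing the violating action and then quitting forever. Player 2 is symmetric.

Thus $V_k'\in B(W)$ almost surely. Since $V_k$ is a conditional expectation of $V_k'$, it lies almost surely in the compact set $\operatorname{conv}B(W)$. Hence $W$ is stable. ∎

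### 2.3 Two-counter machines

A two-counter machine has finitely many locations and two counters with values in $\mathbb N$. We name the counters by the primes $2$ and $3$. Each location $\ell$ is halting or carries one of two instructions:

- *increment* counter $p$ and go to $\ell'$;
- *test* counter $p$: if it is zero, go to $\ell'$, and otherwise decrement it and go to $\ell''$.

It is undecidable whether a given machine halts from zero counters. There is also a fixed machine for which it is undecidable whether it halts from a given configuration [Min67].

## 3 Probability raising and rule systems

Read a vector $v\in[0,1]^2$ as the recall $v_1=\mathsf{tp}/(\mathsf{tp}+\mathsf{fn})$ and the specificity $v_2=\mathsf{tn}/(\mathsf{tn}+\mathsf{fp})$ of a classifier. The probability-raising condition becomes $v_1v_2>(1-v_1)(1-v_2)$. Our equilibria will raise the odds by a factor of at most two:
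$$v_1v_2\le2(1-v_1)(1-v_2).\tag{PR}$$
Apart from the point $(1,0)$, equality holds exactly on the curve
$$\gamma(t)=\Big(\frac{t}{1+t},\ \frac{2}{2+t}\Big),\qquad t\ge0.$$
Its normal vector at $\gamma(t)$ is
$$n(t)=(\nu(t),1),\qquad \nu(t)=\frac{2(1+t)^2}{(2+t)^2}\in\big[\tfrac12,2\big).$$
Computations will take place on the arc with parameters in $J=[\frac12,\frac{11}{20}]$. We also need the chord from $\gamma(1)$ to $(1,0)$, parametrized by
$$e(t)=\Big(\frac{1+t}{2},\ \frac{2(1-t)}{3}\Big),\qquad t\in[0,1].$$
It satisfies
$$4e_1(t)+3e_2(t')=4+2(t-t').\tag{4}$$
Let $F$ consist of $(0,0)$, $(0,1)$ and the points of this chord.

**Lemma 3.1 (Curvature).**

*(a) For $s,t\ge0$ we have $n(s)\cdot(\gamma(t)-\gamma(s))\le0$, with equality only for $s=t$. For $s,t\in J$ this value is at most $-(t-s)^2/13$.*

*(b) Every $g\in F$ lies in $[0,1]^2$ and satisfies $4g_1+3g_2\le4$ and $g_1+2g_2\le2$. Moreover, $n(s)\cdot(g-\gamma(s))$ is at most $0$ for $s\ge0$, and at most $-1/100$ for $s\in J$.*

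*Proof.* We have
$$\gamma_1(t)-\gamma_1(s)=\frac{t-s}{(1+s)(1+t)},\qquad \gamma_2(t)-\gamma_2(s)=\frac{-2(t-s)}{(2+s)(2+t)}.\tag{5}$$
Therefore
$$n(s)\cdot(\gamma(t)-\gamma(s))=\frac{-2(t-s)^2}{(2+s)^2(1+t)(2+t)}.$$
The denominator is below $26$ on $J$, which proves (a).

For (b), linearity and monotonicity reduce the upper bounds to the points $(0,1)=\gamma(0)$, $(\frac12,\frac23)=\gamma(1)$ and $(1,0)$. They satisfy both linear inequalities. The respective values of $n(s)\cdot(g-\gamma(s))$ are $-s^2$, $-(1-s)^2/3$ and $-2$, each divided by $(2+s)^2$. ∎

**Definition 3.2 (Rule system).** A *rule* is a triple $(I,T_1,T_2)$. Here $I\subseteq J$ is a closed interval with rational endpoints, possibly a single point. The maps $T_1,T_2$ are rational affine maps with slopes in $(0,3]$ that send $I$ into $J$.

A *rule system* is a finite set of rules. Its *survivor set* is the largest set $Z\subseteq J$ such that for every $t\in Z$ some rule satisfies $t\in I$ and $T_1(t),T_2(t)\in Z$. ◁

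The largest such set exists because the property is preserved under unions. By maximality, $t\in Z$ holds if and only if some rule satisfies $t\in I$ and $T_1(t),T_2(t)\in Z$.

### 3.1 Examples and simple properties of rule systems

**Example 3.3 (Powers of three).** Identify $z\in[0,1]$ with $\frac12+\frac z{20}\in J$. Take two rules, each with $T_1=T_2$. The first applies at $z=1$ and keeps $z$ fixed. The second applies on $[0,\frac13]$ and sends $z$ to $3z$. A positive $z$ cannot be tripled forever, so it survives only by reaching $1$. Hence $Z$ corresponds to $\{0\}\cup\{3^{-k}:k\ge0\}$. ◁

Such tests suffice to simulate counters.

**Lemma 3.4.** *From a two-counter machine one can compute a rule system and a computable encoding of configurations by rational points of $J$ such that a configuration is non-halting if and only if its code survives. All intervals of the rules, their images and all codes lie in $[\frac12,\frac{21}{40}]$.*

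*Proof.* Add a location $\mathsf{chk}_P$ for each nonempty $P\subseteq\{2,3\}$, and number all locations from $0$ to $N-1$. For $z\in[0,1]$ put
$$\langle\ell,z\rangle=\frac12+\frac{2\ell+z}{80N}.$$
Different locations occupy disjoint intervals. The configuration with location $\ell$ and counter values $a,b$ has the code $\langle\ell,2^{-a}3^{-b}\rangle$.

The rules at $\langle\ell,z\rangle$ are listed below. The symbol $\bar p$ denotes the prime other than $p$, and a single successor means $T_1=T_2$. Halting locations have no rule.

| location $\ell$ | range of $z$ | successors |
|---|---|---|
| $\mathsf{chk}_P$ | $\{1\}$ | $\langle\mathsf{chk}_P,z\rangle$ |
| $\mathsf{chk}_P$, for each $p\in P$ | $[0,1/p]$ | $\langle\mathsf{chk}_P,pz\rangle$ |
| increment $p$ | $[0,1]$ | $\langle\ell',z/p\rangle$ |
| test $p$ | $[0,1]$ | $\langle\ell',z\rangle$ and $\langle\mathsf{chk}_{\{\bar p\}},z\rangle$ |
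| test $p$ | $[0,1/p]$ | $\langle\ell'',pz\rangle$ and $\langle\mathsf{chk}_{\{2,3\}},pz\rangle$ |

As in Example 3.3, a point $\langle\mathsf{chk}_P,z\rangle$ with $z>0$ survives exactly when $1/z$ is a possibly empty product of primes from $P$. At the code of a test configuration, exactly one applicable rule therefore has a surviving check. It is the rule that matches the move of the machine.

Consequently, the code of a configuration at a non-halting location survives if and only if the code of its successor does. By backward induction, no code on a halting run survives. The codes on an infinite run, together with $Z$, form a set with the property of Definition 3.2, so they all survive. ∎

## 4 Realizing rule systems in repeated games

We first state the main result of this section.

**Theorem 4.1 (Realization).** *From a rule system with survivor set $Z$ one can compute a stage game $G$ with the following properties.*

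*(a) Every $v\in\mathcal E(G)$ lies in $[0,1]^2$ and satisfies* (PR).

*(b) For $t\in J$, we have $\gamma(t)\in\mathcal E(G)$ if and only if $t\in Z$.*

*(c) Let $s\in J\setminus Z$ and $0<h\le1/20$. Suppose that the interval of every rule either equals $\{s\}$ or has distance at least $h$ from $s$. Then every $v\in\mathcal E(G)$ satisfies $n(s)\cdot(v-\gamma(s))\le-h^2/13$.*

The proof takes up the rest of this section. Each rule will be played as a $4\times4$ block of actions. The mixed action of player 2 carries a parameter $t$, which promises $\gamma_1(t)$ to player 1. The mixed action of player 1 carries a parameter $t'$, which promises $\gamma_2(t')$ to player 2.

One diagonal cell of the block continues on the chord $e$. By (4), this excludes $t>t'$ and keeps the payoff below the curve. Two further diagonal cells continue at $\gamma(T_1(t))$ and $\gamma(T_2(t))$. The block can reach the curve only if both of these continuations are available.

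### 4.1 Construction of the stage game

Put $\varepsilon=1/100$.

**Notation 4.2 (Planned play for a rule).** Fix a rule $(I,T_1,T_2)$. For $t\in I$ define distributions $\hat x(t)$ and $\hat y(t)$ on $\{0,1,2,3\}$ by
$$\hat x_0(t)=\frac{\varepsilon}{2+t},\quad \hat x_i(t)=\varepsilon\,\frac{2+T_i(t)}{2+t},\qquad \hat y_0(t)=\frac{\varepsilon}{1+t},\quad \hat y_i(t)=\varepsilon\,\frac{1+T_i(t)}{1+t}\qquad(i=1,2).$$
The remaining mass goes to index $3$. All entries are at least $1/255$.

The planned continuation payoffs, with rows $i$ and columns $j$ in $\{0,1,2,3\}$, are
$$\big(\hat w^{ij}(t)\big)=\begin{pmatrix} e(t)&(1,0)&(1,0)&(1,0)\\ (0,1)&\gamma(T_1(t))&(1,0)&(1,0)\\ (0,1)&(0,1)&\gamma(T_2(t))&(1,0)\\ (0,1)&(0,1)&(0,1)&(1,0)\end{pmatrix}.$$
◁

**Lemma 4.3.** *One can compute vectors $g^{ij}\in\mathbb Q^2$ such that for all $t\in I$*
$$\begin{aligned}\gamma_1(t)&=\sum_j\hat y_j(t)\big((1-\delta)g^{ij}_1+\delta\hat w^{ij}_1(t)\big)&&\text{for each row } i,\\ \gamma_2(t)&=\sum_i\hat x_i(t)\big((1-\delta)g^{ij}_2+\delta\hat w^{ij}_2(t)\big)&&\text{for each column } j.\end{aligned}\tag{6}$$
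*Moreover, $\hat y(t)$ is a rational affine function of $\gamma_1(t)$, and $\hat x(t)$ is a rational affine function of $\gamma_2(t)$.*

*Proof.* Consider the vector space of functions $a+b/(1+t)$ with $a,b\in\mathbb Q$. It consists of the rational affine functions of $t$ divided by $1+t$, and also of the rational affine functions of $\gamma_1(t)$. It contains every $\hat y_j$.

It also contains every product $\hat y_j\hat w_1^{ij}$. Indeed, the only non-constant continuations give
$$\hat y_0e_1=\frac\varepsilon2,\qquad \hat y_i\,\gamma_1(T_i)=\frac{\varepsilon T_i}{1+t}.$$
So for each row $i$ we can write $\gamma_1-\delta\sum_j\hat y_j\hat w_1^{ij}=a+b/(1+t)$. Set $g_1^{i0}=(a+b/\varepsilon)/(1-\delta)$ and $g_1^{ij}=a/(1-\delta)$ for $j>0$. This gives the first identity.

For player 2, use the functions $a+b/(2+t)$. The relevant products are $\hat x_0e_2=\frac{2\varepsilon(1-t)}{3(2+t)}$ and $\hat x_i\,\gamma_2(T_i)=\frac{2\varepsilon}{2+t}$, and the same argument applies. ∎

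**Blocks.** The game has two kinds of blocks.

- For each rule there is a *rule block*, with four actions per player and the payoffs $g^{ij}$ of Lemma 4.3.
- Let $m=\lceil1/\delta\rceil$. For each of the vectors $(0,1)$ and $e(k/m)$ with $0\le k\le m$, there is a *simple block* with one action per player and this payoff.

Different blocks have disjoint actions. We call all these actions *regular*. Let $C\ge1$ be an integer bound on the absolute values of the payoffs inside blocks, and put $K=600C/(1-\delta)$.

**Objections.** For a rule block and distributions $x,y$ on $\{0,1,2,3\}$, define
$$\varphi_1(y)=\min_{t\in I}\big(\gamma_1(t)+K\|y-\hat y(t)\|_1\big),\qquad \varphi_2(x)=\min_{t\in I}\big(\gamma_2(t)+K\|x-\hat x(t)\|_1\big).$$
Use $\gamma_1(t)$ as the variable in the first minimum. By Lemma 4.3, the epigraph of $\varphi_1$ is then a projection of a rational polyhedron. Hence $\varphi_1(y)$ is the maximum of finitely many rational linear forms $c\cdot y$ on the simplex. Fourier–Motzkin elimination computes these forms.

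For each form $c$, player 1 gets an *objection* to the block. This action pays her $c_j/(1-\delta)$ against action $j$ of the block, and $0$ against every other action. Player 2 gets objections from $\varphi_2$ in the same way.

**Remaining payoffs.** Each player also has the action $\mathsf{quit}$, which always pays her $0$. Choose an integer $\Lambda$ that exceeds $2C/(1-\delta)$ and every payoff of an objection. A player who takes a regular action receives $-\Lambda$ unless the other player takes a regular action of the same block.

This defines $G$. The game allows quitting. Every action profile has total payoff at most $2C$, since outside the blocks the total is at most $0$. By (2) and (3), the maximum of $w_1+w_2$ on a stable set $W$ is at most $2C$. Thus
$$W\subseteq[0,2C]^2.\tag{7}$$

### 4.2 From surviving points to equilibria

**Lemma 4.4.** *If $t\in Z$, then $\gamma(t)\in\mathrm{SPE}(G)$.*

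*Proof.* Let $X=\gamma(Z)\cup e([0,1])\cup\{(0,1)\}$. By Lemma 2.2 it suffices to show $X\subseteq B(X)$. Each point will be enforced within one block, with all actions of that block in the supports.

The point $(0,1)$ is enforced by its simple block, with itself as continuation.

The intervals $(1-\delta)k/m+[0,\delta]$ for $0\le k\le m$ cover $[0,1]$. So every $e(t)$ equals $(1-\delta)e(k/m)+\delta e(t^+)$ for some $k$ and some $t^+\in[0,1]$. We use the simple block with payoff $e(k/m)$ and the continuation $e(t^+)$.

For $t\in Z$, choose a rule with $t\in I$ and $T_1(t),T_2(t)\in Z$. We use $\hat x(t)$, $\hat y(t)$ and the continuations $\hat w^{ij}(t)\in X$. Condition (E1) for $v=\gamma(t)$ is exactly (6).

It remains to check (E2). For actions of the block in use, it follows from (E1) because continuations are nonnegative. For objections of player 1 to this block, it follows from $\varphi_1(\hat y(t))\le\gamma_1(t)$, and likewise for player 2. All other actions pay at most $0$. ∎

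### 4.3 From equilibria to surviving points

Fix a stable set $W$. An equilibrium may use the game in unplanned ways, for instance by mixing over several blocks or by objecting with positive probability. We first reduce all such behavior to two cases.

**Lemma 4.5 (Reduction to a single block).** *Every $v\in B(W)$ is of one of the following types.*

- **(T1)** *$v\le(1-\delta)g+\delta w$ for some $g\in F$ and $w\in W$.*
- **(T2)** *There are a rule $(I,T_1,T_2)$, parameters $t,t'\in I$, numbers $\xi_1,\xi_2\ge0$ and points $w^{ij}\in W$ such that $v\le(\gamma_1(t)+\xi_1,\ \gamma_2(t')+\xi_2)$ and*
$$\begin{aligned}\xi_1&\le\sum_j\hat y_j(t)\big(w_1^{ij}-\hat w_1^{ij}(t)\big)&&\text{for each row } i,\\ \xi_2&\le\sum_i\hat x_i(t')\big(w_2^{ij}-\hat w_2^{ij}(t')\big)&&\text{for each column } j.\end{aligned}\tag{8}$$

*Proof.* Let $x,y,w^{ab}$ enforce $v$. If neither support contains a regular action, all stage payoffs are $0$. By (2) and the convexity of $W$, we have type (T1) with $g=(0,0)$.

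Otherwise, by symmetry, suppose that player 1 uses an action $i$ of some block. Let $\mu$ be the probability that $y$ assigns to this block. Each action outside the block contributes at most $-(1-\delta)\Lambda+2C<0$ to (E1), by (7). Since $v_1\ge0$, we get $\mu>0$. So player 2 also uses the block.

Let $\bar x,\bar y$ be the mixed actions conditioned on the block, and put $\tilde v_1=v_1/\mu\ge v_1$. Write $g^{ij}$ for the payoffs of the block. Dropping the negative contributions from (E1) gives
$$\tilde v_1\le\sum_j\bar y_j\big((1-\delta)g_1^{ij}+\delta w_1^{ij}\big)\qquad\text{whenever }\bar x_i>0.\tag{9}$$
In the same way we obtain $\tilde v_2\ge v_2$ and the corresponding inequalities for columns. For a simple block, this gives type (T1).

Now consider a rule block. Condition (E2) for the objections gives $v_1\ge\mu\,\varphi_1(\bar y)$. Hence there is $t\in I$ with
$$\xi_1:=\tilde v_1-\gamma_1(t)\ \ge\ K\|\bar y-\hat y(t)\|_1.\tag{10}$$
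Define $t'$ and $\xi_2$ in the same way for player 2.

Each bracket in (9) has absolute value at most $2C$. So $\tilde v_1\le2C$, and (10) gives $\|\bar y-\hat y(t)\|_1\le1/300$. All entries of $\hat y(t)$ are at least $1/255$, so $\bar y$ has full support. The same holds for $\bar x$. Thus (9) is valid for all four rows.

Replace $\bar y$ by $\hat y(t)$ in (9) and subtract (6). This gives
$$\xi_1\le\delta\sum_j\hat y_j(t)\big(w_1^{ij}-\hat w_1^{ij}(t)\big)+2C\|\bar y-\hat y(t)\|_1.$$
By (10), the last term is at most $(1-\delta)\xi_1$. Subtracting $(1-\delta)\xi_1$ and dividing by $\delta$ yields the first line of (8). The second line is symmetric. ∎

Next we show that the chord and the two corners used in Notation 4.2 cannot be exceeded.

**Lemma 4.6 (Linear bounds).** *Every $w\in W$ lies in $[0,1]^2$ and satisfies $4w_1+3w_2\le4$ and $w_1+2w_2\le2$.*

*Proof.* On $J$ we have $\gamma_1\le0.36$ and $\gamma_2\le0.8$. Let $M_1,M_2$ be the maxima of the two coordinates on $W$. For type (T2), row $0$ and column $0$ of (8) give
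$$\xi_1\le M_1-1+\varepsilon,\qquad \xi_2\le M_2-1+\varepsilon.\tag{11}$$
Here we use that $\hat w_1^{0j}=1$ and $\hat w_2^{i0}=1$ for $i,j>0$, that $e\ge0$, and that $\hat x_0,\hat y_0\le\varepsilon$.

So a point of type (T2) has $v_1<M_1$ and $v_2<M_2$. By (3), some point of type (T1) has $v_1\ge M_1$. This gives $M_1\le(1-\delta)+\delta M_1$, that is, $M_1\le1$. Likewise $M_2\le1$.

Now (11) shows that every point of type (T2) satisfies $v\le(0.37,0.81)$. Such points satisfy both linear inequalities. Let $f(w)\le c$ be one of these inequalities, and suppose that $M=\max_Wf>c$. The point given by (3) must then have type (T1). Lemma 3.1(b) gives $M\le(1-\delta)c+\delta M$, a contradiction. ∎

For $s\ge0$, measure how far $W$ extends beyond the tangent at $\gamma(s)$ by the continuous function
$$\Delta(s)=\max_{w\in W}\ n(s)\cdot\big(w-\gamma(s)\big).$$
The following estimate is the core of the proof.

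**Lemma 4.7 (Contraction).** *Let $v$ have type* (T2)*, with rule $(I,T_1,T_2)$ and parameters $t,t'$. There are $\lambda_1,\lambda_2>0$ with $\lambda_1+\lambda_2\le\frac12$ such that the number*
$$D=\lambda_1\Delta(T_1(t))+\lambda_2\Delta(T_2(t))$$
*has the following properties.*

*(a) $n(s)\cdot(v-\gamma(t))\le D$ for all $s\ge0$.*

*(b) If $t=t'$, then $D\ge0$.*

*Proof.* Abbreviate $\hat x_i=\hat x_i(t')$ and $\hat y_j=\hat y_j(t)$. Choose the weights
$$(\alpha_0,\beta_0)=(4,3),\qquad(\alpha_i,\beta_i)=\varepsilon^i\,n(T_i(t))\quad(i=1,2),\qquad(\alpha_3,\beta_3)=(0,0).$$
Multiply the inequality for row $i$ in (8) by $\alpha_i\hat x_i$ and the one for column $j$ by $\beta_j\hat y_j$, and add them all. The left-hand side is at least $4\hat x_0\xi_1+3\hat y_0\xi_2\ge\varepsilon(\xi_1+\xi_2)$. Hence
$$\varepsilon(\xi_1+\xi_2)\le\sum_{i,j}\hat x_i\hat y_jS_{ij},\qquad S_{ij}=\alpha_i\big(w_1^{ij}-\hat w_1^{ij}(t)\big)+\beta_j\big(w_2^{ij}-\hat w_2^{ij}(t')\big).$$

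We bound each $S_{ij}$. Recall that $\frac12\le\nu<2$ and that $W$ is nonnegative.

- For $i<j$ we have $\beta_j\le\frac34\alpha_i$. By Lemma 4.6, $S_{ij}\le\alpha_i\big(w_1^{ij}-1+\frac34w_2^{ij}\big)\le0$.
- For $i>j$ we have $\alpha_i\le\frac12\beta_j$. By Lemma 4.6, $S_{ij}\le\beta_j\big(\frac12w_1^{ij}+w_2^{ij}-1\big)\le0$.
- We have $S_{33}=0$. Lemma 4.6 and (4) give $S_{00}\le2(t'-t)$.
- For $i=1,2$, the definition of $\Delta$ and (5) give
$$S_{ii}\le\varepsilon^i\big(\Delta(T_i(t))+\gamma_2(T_i(t))-\gamma_2(T_i(t'))\big)=\varepsilon^i\big(\Delta(T_i(t))+b_i(t'-t)\big).$$
Here $b_i$ is twice the slope of $T_i$ divided by $(2+T_i(t))(2+T_i(t'))$, so $0<b_i<1$.

For $i=1,2$ put $\kappa_i=\varepsilon^{i-2}\hat x_i\hat y_i$. Since $\hat x_i\hat y_i\le2\varepsilon^2$, we have $\kappa_i>0$ and $\kappa_1+\kappa_2\le\frac1{10}$. Dividing by $\varepsilon^2$ yields
$$100(\xi_1+\xi_2)\le\rho\,(t'-t)+\kappa_1\Delta(T_1(t))+\kappa_2\Delta(T_2(t)),\tag{12}$$
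where
$$\rho=\frac{2}{(2+t')(1+t)}+\kappa_1b_1+\kappa_2b_2\in\big[\tfrac12,1\big].$$

By (5), $\gamma_2(t')-\gamma_2(t)=-\rho'(t'-t)$ with $\rho'=\frac{2}{(2+t)(2+t')}\in[\frac14,\frac12]$. So $\rho'/\rho\in[\frac14,1]$. Set $\lambda_i=\kappa_i\rho'/\rho$. Multiplying (12) by $\rho'/\rho$ gives
$$25(\xi_1+\xi_2)\le\rho'(t'-t)+D.$$
This proves (b). For (a), we use $\nu(s)<2$ and obtain
$$n(s)\cdot(v-\gamma(t))\le2(\xi_1+\xi_2)-\rho'(t'-t)\le D.$$
∎

**Proof of Theorem 4.1.** By (1) and Lemma 2.3, each point of $\mathcal E(G)$ lies in a stable set $W$. Fix such a set.

For $s\ge0$, use (3) to choose $v\in B(W)$ with $n(s)\cdot(v-\gamma(s))\ge\Delta(s)$. If $v$ has type (T1), then $\Delta(s)\le(1-\delta)\,n(s)\cdot(g-\gamma(s))+\delta\Delta(s)$, and hence
$$\Delta(s)\le n(s)\cdot(g-\gamma(s))\qquad\text{for some }g\in F.\tag{13}$$
If $v$ has type (T2), Lemma 4.7(a) gives
$$\Delta(s)\le n(s)\cdot(\gamma(t)-\gamma(s))+D.\tag{14}$$

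*Part (a).* Suppose that $\eta=\max_J\Delta$ is positive, and let $s\in J$ attain it. By Lemma 3.1, inequality (13) is impossible and (14) gives $\eta\le\eta/2$. So $\Delta\le0$ on $J$. It follows that $D\le0$ in every instance of (14). Hence $\Delta(s)\le0$ for all $s\ge0$.

Let $w\in W$, so $w\in[0,1]^2$ by Lemma 4.6. If $w_1<1$, then $w_1=\gamma_1(s)$ for some $s\ge0$, and $\Delta(s)\le0$ gives $w_2\le\gamma_2(s)$. If $w_1=1$, Lemma 4.6 gives $w_2=0$. In both cases $w$ satisfies (PR).

*Part (b).* Let $s\in J$ with $\Delta(s)=0$. Lemma 3.1(b) excludes (13), so (14) holds. Both of its terms are nonpositive, and therefore both vanish. This means that $t=s$ and $\Delta(T_1(s))=\Delta(T_2(s))=0$. Thus the zeros of $\Delta$ in $J$ have the property of Definition 3.2, and so
$$\Delta(s)<0\qquad\text{for all }s\in J\setminus Z.\tag{15}$$
In particular, $\gamma(s)\notin W$ for these $s$. The converse direction follows from Lemma 4.4 and (1).

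*Part (c).* If (13) holds, then $\Delta(s)\le-1/100\le-h^2/13$. Otherwise $v$ has type (T2).

Suppose that the interval of its rule is $\{s\}$. Then $t=t'=s$, and Lemma 4.7(b) gives $D\ge0$. But $s\notin Z$, so $T_1(s)$ or $T_2(s)$ lies outside $Z$. By (15) and $\Delta\le0$ we get $D<0$, a contradiction.

Hence $|t-s|\ge h$. Now (14) and Lemma 3.1(a) give $\Delta(s)\le-h^2/13$. ∎

## 5 Undecidability and inapproximability

We now answer the questions from the introduction. All statements hold for every rational $\delta\in(0,1)$ and for each of the four sets $\mathcal E(G)$.

### 5.1 Deciding equilibrium payoffs

**Theorem 5.1.** *There is a fixed two-player stage game $G$ for which the following problems are undecidable, given $v\in\mathbb Q^2$:*

*(a) Is $v\in\mathcal E(G)$?*

*(b) Is there $v'\in\mathcal E(G)$ with $v'\ge v$?*

*Proof.* Take a fixed machine whose halting problem is undecidable, and apply Lemma 3.4 and Theorem 4.1. If $t$ is the code of a configuration, then $\gamma(t)$ is rational. It belongs to $\mathcal E(G)$ exactly when the machine does not halt from that configuration. This proves (a).

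The point $\gamma(t)$ lies in $(0,1)^2$ and satisfies (PR) with equality. So no other point of $[0,1]^2$ that dominates it satisfies (PR). By Theorem 4.1(a), the two problems agree on these inputs. ∎

### 5.2 Approximating optimal equilibria

Theorem 5.1 concerns exact equality with a boundary point. Part (c) of Theorem 4.1 turns it into a gap.

**Theorem 5.2.** *From a two-counter machine one can compute a two-player stage game $G'$ with the following properties.*

*(a) If the machine does not halt from zero counters, then $(1,1)\in\mathrm{SPE}(G')$.*

*(b) If it halts, then every $v\in\mathrm{NE}^{\mathrm{pub}}(G')$ satisfies $v_1+v_2\le0$.*

*Proof.* Take the rule system of Lemma 3.4, and let $t_0$ be the code of the initial configuration. Put $s=\frac{11}{20}$. Add the rule with interval $\{s\}$ and $T_1(t)=T_2(t)=t-s+t_0$. No other rule involves $s$, so $s$ survives exactly when the machine does not halt. All other intervals have distance at least $h=\frac1{40}$ from $s$.

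Let $G$ be the game from Theorem 4.1. If the machine does not halt, then $\gamma(s)\in\mathrm{SPE}(G)$. If it halts, every $v\in\mathrm{NE}^{\mathrm{pub}}(G)$ satisfies $n(s)\cdot(v-\gamma(s))\le-1/20800$. Define $G'$ by
$$u_1'=1+41600\,\nu(s)\big(u_1-\gamma_1(s)\big),\qquad u_2'=1+41600\big(u_2-\gamma_2(s)\big).$$
This transformation preserves equilibria and sends $\gamma(s)$ to $(1,1)$. It sends $v$ to a vector with total $2+41600\,n(s)\cdot(v-\gamma(s))$. Both claims follow. ∎

Let $\mathrm{opt}(G)=\sup\{v_1+v_2:v\in\mathcal E(G)\}$.

**Corollary 5.3.** *No algorithm performs any of the following tasks for all two-player stage games $G$:*

*(a) compute a rational number within distance $\frac12$ of $\mathrm{opt}(G)$;*

*(b) compute a finite set of rational points within Hausdorff distance $\frac14$ of $\mathcal E(G)$;*

*(c) enumerate rational lower bounds on $\mathrm{opt}(G)$ that converge to it.*

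*Proof.* In Theorem 5.2, $\mathrm{opt}(G')$ is at least $2$ or at most $0$. An algorithm for (a) or (b) would distinguish these cases and decide halting. An algorithm for (c) would produce a positive bound exactly when the machine does not halt. Running it in parallel with the machine would again decide halting. ∎

By rescaling, (a) and (b) remain impossible for stage payoffs in $[0,1]$ when the allowed error is part of the input.

### 5.3 The shape of the payoff set

**Corollary 5.4.** *There is a two-player stage game $G$ for which $\mathcal E(G)$ is not semialgebraic.*

*Proof.* Apply Theorem 4.1 to Example 3.3. The intersection of $\mathcal E(G)$ with the semialgebraic arc $\gamma(J)$ is countably infinite, which is impossible for a semialgebraic set. ∎

**Remark 5.5 (Stochastic games).** A repeated game can be viewed as a concurrent stochastic game with one non-terminal state. After the actions $(a,b)$, the game ends with probability $1-\delta$ and pays $u(a,b)$. Otherwise it returns to that state. The results above therefore also apply to two-player concurrent stochastic games with terminal rewards and observed actions, even if they terminate almost surely under all strategies. ◁

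## 6 Conclusion

We showed that the equilibrium payoffs of two-player discounted repeated games can be neither decided nor approximated. The proof makes all equilibria obey a quadratic probability-raising constraint and stores a computation in the points where this constraint is tight.

### Pure vs. mixed strategies

With a public signal and pure strategies, the two-player payoff set is a polygon [AS14]. Private mixing allows the probabilities of a mixed action to carry a real parameter, which the other player's incentives tie to her payoff. This produces the curved boundary. The number of players in our results is optimal, since a single player simply repeats a best action.

### Inner vs. outer approximations

The iteration of [APS90] approaches the subgame-perfect payoffs from the outside. Corollary 5.3 shows that, with mixed strategies, no general method can certify when such an approximation is close. It also rules out a general method that converges from the inside. These statements concern exact equilibria, as our construction relies on incentive constraints that hold with equality.

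### Future directions

Our games have many actions. It remains to determine the smallest number of actions for which the problem is undecidable, and in particular whether it is decidable for $2\times2$ games such as the prisoner's dilemma. The construction also leaves open the case of pure strategies and public randomization with three or more players.
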